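# Concentration of entropy dissipation for scalar conservation laws in several space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the entropy dissipation of every bounded entropy solution of a scalar conservation law with smooth, genuinely nonlinear flux is concentrated on its shocks, in two, three and four space dimensions. We also show that the corresponding statement for weak solutions with finite entropy production is false for every such flux, in every space dimension $d\ge2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $A\in C^\infty(\mathbb R;\mathbb R^n)$ and $a=A'$. We consider bounded weak solutions of
$$\operatorname{div}A(u)=0. \tag{1}$$
An evolution equation in $d$ space dimensions is the case $n=d+1$, $A_1(v)=v$. We assume throughout:

**(H)** For every $v$, the vectors $a(v),a'(v),a''(v),\dots$ span $\mathbb R^n$.

On compact intervals, (H) is equivalent to the genuine nonlinearity condition of Lions, Perthame and Tadmor [LPT], namely $|\{v:|a(v)\cdot\xi|<\delta\}|\le C\delta^\alpha$ for all unit $\xi$; see [S, §2.3]. The model is Burgers' equation, $a(v)=(1,v,\dots,v^d)$.

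Define the distributions
$$m_v=-\operatorname{div}\big[(A(u)-A(v))\mathbf 1_{u>v}\big],\qquad m=m_v\,dv .$$
Then $u$ is an *entropy solution* if every $m_v\ge0$, and a *finite-entropy solution* if $m$ is a signed Radon measure. For an entropy $\eta$ with flux $q_\eta'=\eta'a$, one has $\operatorname{div}q_\eta(u)=-\int\eta''(v)\,m(\cdot,dv)$. Let $\nu$ be the $x$-marginal of $|m|$. The *jump set* is
$$J=\Big\{x:\limsup_{r\to0}r^{1-n}\nu(B_r(x))>0\Big\}.$$

### Previous results

De Lellis, Otto and Westdickenberg [DOW] proved, for finite-entropy solutions, that $J$ is rectifiable, that $u$ has traces $u^\pm$ on $J$, and that the entropy production on $J$ is given by the usual jump formula. The *concentration conjecture* asserts that $\nu(\Omega\setminus J)=0$; see [DOW, COW, S]. It holds for $BV$ solutions by Vol'pert's chain rule.

For $d=1$ it was proved for entropy solutions by De Lellis–Rivière [DR] and Bianchini–Marconi [BM], and for finite-entropy solutions by Marconi [M] and Ancona–Marconi–Talamini [AMT].

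For $d\ge2$ the best result is due to Silvestre [S]: an entropy solution is continuous at every point outside $J$, and $\nu$ vanishes outside the *closure* of $J$. See also [BBM] for continuous solutions. This gives no information on $\nu$ when $J$ is dense. The multidimensional problem is recorded as open in [AMT] (2026).

### New results

**Theorem 1.** *Let $n\le5$, that is, $d\le4$. Every bounded entropy solution of (1) satisfies $\nu(\Omega\setminus J)=0$. Consequently, for every $C^2$ entropy,*
$$\operatorname{div}q_\eta(u)=\big(q_\eta(u^+)-q_\eta(u^-)\big)\cdot\mathbf n\;\mathcal H^{n-1}\llcorner J .$$

**Theorem 2.** *Let $n\ge3$, that is, $d\ge2$. There is a bounded finite-entropy solution of (1) on $\mathbb R^n$, continuous outside an $\mathcal H^{n-1}$-null set, such that $\nu\ne0$ and $\nu$ vanishes on every Borel set of $\sigma$-finite $\mathcal H^{n-1}$ measure. In particular, $\nu(J)=0$.*

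*The solution is periodic in $n-1$ directions and equals an admissible planar shock outside a slab. Per period, the negative part of $m$ can be made an arbitrarily small fraction of the positive part.*

For entropy solutions with $d\ge5$, the conjecture is not decided here.

### Method

Our argument has parallels with that of Lamy, Lorent and Peng [LLP]. They pair a solution with its own translates to obtain a signed quantity that is small because of its divergence structure. They then show that a defect vanishes because a pointwise formula for a whole family of entropy productions is incompatible with an a priori bound.

In our setting the formula is $\operatorname{div}q_\eta(u)=-\eta''(u)\nu$ outside $J$. It is singular for a Kruzhkov entropy whose kink lies at $u(x)$. Pairing $u$ with its translates, however, bounds the production of Kruzhkov entropies with kinks at the nearby values $u(y)$. Sections 2–4 show that these two facts force $\nu=0$ outside $J$.

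Section 5 constructs the counterexample. A comparison of the same kind shows that its entropy production is diffuse.

## 2. Preliminaries

The definition of $m_v$ gives
$$m_w-m_v=\operatorname{div}\int_v^w a(z)\mathbf 1_{u>z}\,dz. \tag{2}$$
On any open set, $m_v$ vanishes when $v$ lies above or below the essential range of $u$. For entropy solutions, testing with a cutoff gives $m_v(B_r)+\nu(B_r)\le Cr^{n-1}$ whenever $B_{2r}\subset\Omega$.

We call $u$ continuous at $x$ if its essential oscillation on $B_r(x)$ tends to zero, and then $u(x)$ denotes the limit value. Over the continuity points, $m$ is carried by
$$\Gamma_u=\{(x,u(x)):u\text{ is continuous at }x\}.$$

We use three known facts about bounded entropy solutions.

* **(A)** $u\in W^{s,1}_{\rm loc}$ for some $s>0$ ([LPT]; [S, §5]).
* **(B)** If $B_{2r}\subset\Omega$ and $V=(u-k)_\pm$, then $\|V\|_{L^\infty(B_r)}\le C\big(r^{-n}\int_{B_{2r}}V\big)^\theta$ for some $\theta>0$. This is the De Giorgi estimate of [S].
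* **(C)** $u$ is continuous at every point outside $J$ [S].

The constants in (A) and (B) are uniform under uniform bounds on $\|u\|_\infty$, $\|a\|_{C^1}$ and the genuine nonlinearity constants. By (C), Theorem 1 follows once we prove $m(\Gamma_u)=0$.

The next lemma keeps the term that is discarded in Kruzhkov's doubling of variables [K]. This term also appears in Perthame's uniqueness proof [P].

**Lemma 3.** *Let $u$ be an entropy solution and $0\le\zeta\in C_c^\infty(\Omega)$. For every Borel function $k\ge0$ supported in a sufficiently small ball about $0$,*
$$\iint\zeta(x)k(y-x)\,m_{u(y)}(dx)\,dy\le C\int k(h)|h|^s\,dh .$$

*Proof.* This is an inequality between measures in the variable $h$, so we may assume that $k$ is smooth. Put $\Psi(x,y)=\zeta(x)k(y-x)$ and $q(v,w)=(A(v)-A(w))\mathbf 1_{v>w}$. Since $q(v,w)-q(w,v)=A(v)-A(w)$, equation (1) gives
$$-\operatorname{div}_xq(u(x),w)=m_w,\qquad-\operatorname{div}_yq(v,u(y))=m_v.$$
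Therefore
$$\iint\Psi\,m_{u(y)}(dx)\,dy+\iint\Psi\,m_{u(x)}(dy)\,dx=\iint q(u(x),u(y))\cdot\nabla\zeta(x)\,k(y-x)\,dx\,dy.$$
Both terms on the left are nonnegative. Now use $|q(v,w)|\le C|v-w|$ and (A). ∎

## 3. Gaps in the range persist

In Sections 3 and 4, $n\le5$. Put $f_*(w)=(1,w,\dots,w^{n-1})$. A *normalized solution* is an entropy solution $U:B_1\to[-2,2]$ of $\operatorname{div}F(U)=0$, where $f=F'$ lies in a fixed small $C^n[-3,3]$ neighbourhood of $f_*$. Facts (A) and (B) are uniform in this class.

In this section $m$ and $\nu$ refer to $U$. Constants depend only on $n$ and a fixed $\sigma>0$. Set
$$D(U)=\int_{B_1}\int_{B_1}\frac{m_{U(y)}(dx)}{|x-y|^{n+\sigma}}\,dy .$$

**Proposition 4.** *There is $\gamma\in(0,1)$ such that every normalized solution satisfies*
$$m\big(\Gamma_U\cap(B_{1/2}\times\mathbb R)\big)\le C\,D(U)^\gamma .$$

When $D(U)$ is small, $U$ almost omits the values at which it dissipates. We will show that, for most $(x,v)$ with respect to $m$, a fixed interval around $v$ is almost omitted at every scale around $x$.

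### 3.1. Two tools

A *profile* is a function $P=\beta\cdot F+\text{const}$ on $[-3,3]$, with $\beta\in\mathbb R^n$. Consider the divided-difference maps
$$\beta\mapsto(P[z_0,\dots,z_k])_{k=1}^n,\qquad\beta\mapsto(P'[z_1,\dots,z_k])_{k=1}^n.$$
For $f=f_*$ they are triangular, with inverses bounded uniformly in the nodes. The bound persists for $f$ near $f_*$. This gives (P1) and (P2) below, and Taylor's formula gives (P3).

**(P1)** On an interval of length $t$, $\operatorname{osc}P\ge c|\beta|t^n$ and $\int|P|\ge c|\beta|t^{n+1}$.

For this, use equally spaced nodes, and integrate over their translates for the second inequality.

**(P2)** If $\beta\neq0$, then $P'$ has at most four zeros. If $z^-<y_1<y_2<y_3<z^+$ and $P'(y_i)=0$, then
$$|\beta|\le\frac{C}{z^+-z^-}\left(\frac{|P'(z^+)|}{(z^+-y_3)^3}+\frac{|P'(z^-)|}{(y_1-z^-)^3}\right).$$

For the inequality, use the first $n$ of the nodes $y_1,y_2,y_3,z^+,z^-$. Property (P2) is the reason for the restriction $n\le5$.

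**(P3)** If $P\ge-\varepsilon$ on $[z-t,z+t]$ and $P(z)\le\varepsilon$, then $|P'(z)|\le2\varepsilon/t+C|\beta|t$.

**Lemma 5.** *There is $N$ such that the following holds for small $\delta>0$. Suppose that $(x,v)\in\operatorname{supp}m$, $B_r(x)\subset B_1$, and*
$$|\{|U-v|<\delta\}\cap B_r(x)|\le\delta^Nr^n.$$
*Then $m_w(B_r(x))\ge\delta^Nr^{n-1}$ for some $w$.*

*Proof.* Rescale so that $x=0$ and $r=1$. On $B_{1/4}$ we have $\operatorname{ess\,inf}U\le v\le\operatorname{ess\,sup}U$. Apply (B) to $(U-v+\delta/2)_+$ and $(v+\delta/2-U)_+$. For a fixed $N_1$ and all large $N$, it follows that $E=\{U>v\}$ and its complement each have measure at least $\delta^{N_1}$ in $B_{1/2}$.

For $|w-v|<\delta$, identity (2) gives
$$(F(w)-F(v))\cdot\nabla\mathbf 1_E=m_w-m_v+\operatorname{div}R_w,\qquad|R_w|\le C\mathbf 1_{|U-v|<\delta}.$$
By (P1) and duality, the convex hull of the vectors $\pm(F(w)-F(v))$ contains the ball of radius $c\delta^n$ about $0$.

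Fix $1<p<n/(n-1)$, so that finite measures embed in $W^{-1,p}$. Nečas' inequality $\|g-\bar g\|_{L^p}\le C\|\nabla g\|_{W^{-1,p}}$ on $B_{1/2}$, where $\bar g$ is the mean of $g$, yields
$$\delta^{N_1/p}\le C\delta^{-n}\Big(\sup_wm_w(B_{1/2})+\delta^{N/p}\Big).$$
The claim follows for large $N$. ∎

### 3.2. Cubes and gaps

Let $D>0$ be an upper bound for $D(U)$. We may assume that $D$ is small. For $j\ge0$ put
$$r_j=\frac{8^{-j}}{100},\qquad t_j=(Dr_j^\sigma)^{1/40},\qquad\varepsilon_j=t_j^{10},\qquad\tau_j=\sum_{i\ge j}t_i\le Ct_j.$$
Use nested grids of cubes of side $r_j/(10n)$, keeping the cubes that meet $B_{1/2}$. Fix a smooth, radially nonincreasing $\varphi$ with $\mathbf 1_{B_1}\le\varphi\le\mathbf 1_{B_2}$. For a cube $Q$ of level $j$ with centre $x_Q$, define
$$\varphi_Q=\varphi\Big(\frac{\cdot-x_Q}{r_j}\Big),\qquad M_Q(w)=r_j^{1-n}\int\varphi_Q\,dm_w .$$
By (2),
$$M_Q'(w)=f(w)\cdot\beta_Q(w),\qquad\beta_Q(w)=-r_j^{1-n}\int\mathbf 1_{U>w}\nabla\varphi_Q,\qquad|\beta_Q|\le C. \tag{3}$$
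Thus $M_Q$ is nonnegative, uniformly Lipschitz and supported in $[-2,2]$.

Given $x$, write $Q_j$ for its cube of level $j$, and $M_j=M_{Q_j}$. Since $\varphi_{Q_{j+1}}\le\varphi_{Q_j}$, we have $M_{j+1}\le CM_j$.

Put $K_Q=r_j^{-n}\int_{B_{2r_j}(x_Q)}M_Q(U(y))\,dy$, and call $Q$ *good* if $K_Q\le\varepsilon_j^2$. Bounded overlap gives
$$\sum_{Q\text{ of level }j}r_j^{n-1}K_Q\le CDr_j^\sigma=C\varepsilon_j^4 .$$
Since $\nu(Q)\le Cr_j^{n-1}$, the bad cubes of level $j$ have total $\nu$-measure at most $C\varepsilon_j^2$.

A *gap* of $Q$ is a connected component $G$ of $\{M_Q>\varepsilon_j\}$. If $Q$ is good, then
$$|\{U\in G\}\cap B_{2r_j}(x_Q)|\le\varepsilon_jr_j^n. \tag{4}$$
Hence $\beta_Q$ oscillates by at most $C\varepsilon_j$ on $G$, and so does $\beta_{Q'}$ for each child $Q'$ of $Q$. By (3) we obtain:

**(G)** If $G$ is a gap of a good cube $Q_j$, each of $M_j$ and $M_{j+1}$ is within $C\varepsilon_j$ of a profile on $\overline G$. These profiles have $|\beta|\le C$, are at least $-C\varepsilon_j$ on $\overline G$, and are at most $C\varepsilon_j$ at its endpoints.

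### 3.3. The exceptional set

With $c>0$ sufficiently small, set
$$\kappa=D^\gamma,\quad\delta_0=c\kappa,\quad\delta_{i+1}=c\kappa(\delta_i/2)^{n+1}\ \ (i=0,1),\quad\delta=\delta_2/2,\quad\mu=c\kappa\delta^{2N}.$$
These are constant multiples of fixed powers of $\kappa$. We can therefore fix $\gamma$ so small that, for small $D$,
$$t_0\le\mu^{100}. \tag{5}$$
All error terms below are absorbed using (5).

Let $Q$ have level $j+1$, and let $(g^-,g^+)$ be a gap of $Q$ on which $\max M_Q\ge\mu$. Call either of the points $z=g^\pm\mp2\tau_j$ a *mark* of $Q$ if $M_Q(z)\le t_j^{7/4}$.

We discard $(x,v)\in B_{1/2}\times[-2,2]$ in any of the following four cases.

**(E1)** $(x,v)\notin\operatorname{supp}m$, or $M_0(v)<\kappa$. This set has $m$-measure at most $C\kappa$.

**(E2)** Some $Q_j$ is bad. This set has measure at most $C\sum\varepsilon_j^2\le C\kappa$.

**(E3)** $M_j(v)<\kappa\int M_j(w)\,dw$ for some $j$.

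Fix $v$. By the layer-cake formula, each such $x$ lies in the inner half of a ball $B\subset B_{3/4}$ with $m_v(B)<\kappa\nu(B)$. Morse's version of the Besicovitch covering theorem [Mo], which allows such off-centre balls, gives a subcover of bounded overlap. So these $x$ have $m_v$-measure at most $C\kappa$. Integration in $v$ gives the same bound for $m$.

**(E4)** For some $j$, some mark $z$ of $Q_{j+1}$ and some $i\ge j+2$, one has $M_i(z)>t_j^{3/2}$.

Fix $Q=Q_{j+1}$ and $z$. The corresponding balls $B_{2r_i}(x_{Q_i})$ lie in $\{\varphi_Q=1\}$ and have $m_z$-measure greater than $t_j^{3/2}r_i^{n-1}$. By Vitali's lemma and $\nu(B_r)\le Cr^{n-1}$, their union has $\nu$-measure at most $Ct_j^{1/4}r_{j+1}^{n-1}$.

Each gap that produces a mark has $\int_GM_Q\ge c\mu^2$, while $\sum_Qr_{j+1}^{n-1}\int M_Q\le C$. Thus (E4) has measure at most $C\mu^{-2}\sum_jt_j^{1/4}\le C\kappa$.

It remains to show that no undiscarded point belongs to $\Gamma_U$.

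### 3.4. Following one gap

Fix an undiscarded $(x,v)$. When $M_j(v)\ge\mu$, let $G_j=(g_j^-,g_j^+)$ be the gap of $Q_j$ containing $v$, and put $d_j^\pm=|g_j^\pm-v|$. We claim that
$$M_j(v)\ge\mu\quad\text{and}\quad d_j^\pm\ge\delta\qquad\text{for all }j. \tag{6}$$
By (4), this claim implies that $\{|U-v|<\delta\}$ has density zero at $x$. Then $(x,v)\notin\Gamma_U$, and Proposition 4 follows.

For $j=0$, (E1) and the Lipschitz bound give $M_0(v)\ge\kappa$ and $d_0^\pm\ge\delta_0$. Assume (6) through level $j$.

By (4) and Lemma 5 on $B_{r_{j+1}/2}(x)$, we have $\max M_{j+1}\ge c\delta^N$. Hence $\int M_{j+1}\ge c\delta^{2N}$, and (E3) gives $M_{j+1}(v)\ge\mu$.

In particular $d_i^\pm\ge c\mu$ for $i\le j+1$. Every profile used below rises from $O(\varepsilon_i)$ to at least $\mu/2$, and so has $|\beta|\ge c\mu$. It remains to prove $d_{j+1}^\pm\ge\delta$.

**Step 1: $v$ is not close to just one endpoint.** Apply (E3), (G) and (P1) to $M_i$ on $G_i$. We get
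$$\kappa\big(c|\beta||G_i|^{n+1}-C\varepsilon_i\big)\le M_i(v)\le C\varepsilon_i+C|\beta|\min d_i^\pm.$$
Therefore
$$\min d_i^\pm\ge c\kappa|G_i|^{n+1}\qquad(i\le j+1). \tag{7}$$

For $i\le j$, call $i$ an *upper cut* if $d_{i+1}^+<d_i^+-t_i$, and a *lower cut* if $d_{i+1}^-<d_i^--t_i$. Let $P_i$ be the profile approximating $M_{i+1}$ on $\overline{G_i}$.

**Step 2: no index is a cut of both kinds.** Otherwise $|P_i|\le C\varepsilon_i$ at the four points
$$g_i^-<g_{i+1}^-<g_{i+1}^+<g_i^+,$$
which are at least $t_i$ apart. On each of the three intervals between them, (P1) gives $\operatorname{osc}P_i\ge c\mu t_i^5\gg\varepsilon_i$. Since $P_i\ge-C\varepsilon_i$, the profile has three local maxima separated by two local minima. This contradicts (P2).

**Step 3: a cut leaves a mark.** Let $i$ be an upper cut. By (P3), $|P_i'(g_{i+1}^+)|\le Ct_i$. Hence $z=g_{i+1}^+-2\tau_i$ satisfies $M_{i+1}(z)\le Ct_i^2$ and is a mark. By (E4),
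$$M_l(z)\le t_i^{3/2}\qquad\text{for all }l>i. \tag{8}$$
The same holds for lower cuts, with $z=g_{i+1}^-+2\tau_i$.

**Step 4: after cuts of both kinds, further cuts are small.** Let $l\le j$ be an upper cut preceded by cuts of both kinds. Let $i$ and $i'$ be the last upper and lower cuts before $l$, with marks $z^+$ and $z^-$. We show that
$$d_{l+1}^+\ge d_{i+1}^+-2t_i^{1/50}. \tag{9}$$

By the induction hypothesis, $z^-\le v-\delta/2$ and $z^+\ge v+\delta/2$. There is no upper cut between $i$ and $l$, so $g_l^+\ge z^++t_i$. Likewise $g_l^-\le z^--t_{i'}$. By (8), (G) and (P3),
$$P_l(z^+)\le2t_i^{3/2},\qquad|P_l'(z^+)|\le Ct_i^{1/2},$$
and the same bounds hold at $z^-$ with $t_{i'}$.

Suppose that (9) fails. Then $w_*=g_{l+1}^+$ lies in $(v,z^+-t_i^{1/50})$, and $|P_l(w_*)|\le C\varepsilon_l$. By (P1), the maximum of $P_l$ on $[w_*,z^+]$ is at least $c\mu t_i^{1/10}$. It is therefore attained at an interior point $y_3$, and the Lipschitz bound gives $z^+-y_3\ge c\mu t_i^{1/10}$.

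Since $w_*-z^-\ge\delta/2\ge t_{i'}^{1/50}$, there is similarly a maximum point $y_1\in(z^-,w_*)$ with $y_1-z^-\ge c\mu t_{i'}^{1/10}$. A local minimum $y_2$ lies between $y_1$ and $y_3$. Now (P2) gives
$$c\mu\le C\delta^{-1}\mu^{-3}\big(t_i^{1/5}+t_{i'}^{1/5}\big),$$
contradicting (5). This proves (9). The statement for lower cuts is symmetric.

**Step 5: conclusion.** As long as one kind of cut has not occurred, the corresponding distance is at least $\delta_0-\tau_0\ge\delta_0/2$. By (7), both distances are then at least $\delta_1$.

Suppose the second kind first occurs at an index $l\le j$. By Step 2, one distance at level $l+1$ is still at least $\delta_1/2$. By (7), both are at least $\delta_2$. In particular, the last cut $i\le l$ of each kind leaves the corresponding distance $d_{i+1}^\pm\ge\delta_2$.

Every later cut is covered by Step 4, and an index $i$ that is not a cut on a given side loses at most $t_i$ on that side. Hence
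$$d_{j+1}^\pm\ge\delta_2-3\sum_it_i^{1/50}\ge\delta.$$
This proves (6) and Proposition 4. ∎

## 4. Proof of Theorem 1

The Wronskian $W=\det(a,a',\dots,a^{(n-1)})$ has isolated zeros. Indeed, at any point, (H) provides linear coordinates in which the components of $a$ vanish to distinct finite orders. The leading coefficient of $W$ is then a nonzero multiple of a Vandermonde determinant.

Since $m=m_v\,dv$, it suffices to prove $m(\Gamma_u\cap(K\times I))=0$, where $K\subset\Omega$ is compact and $I$ is a compact interval on which $W\ne0$.

We use the anisotropic scaling of [S, §3]. For $v\in I$, let $L_{v,H}$ be the matrix with columns $H^ka^{(k)}(v)/k!$, $0\le k<n$. The *box* with parameters $(x,v,H,T)$ is $R=x+TL_{v,H}B_1$. Its rescaled solution is
$$U(y)=\frac{u(x+TL_{v,H}y)-v}{H}.$$
This is an entropy solution with velocity
$$f(w)=L_{v,H}^{-1}a(v+Hw)=f_*(w)+O(H)\quad\text{in }C^n[-3,3].$$
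Under this change of variables, $m$ corresponds to $\omega_R\,m^U$, where
$$\omega_R=H^2T^{-1}|\det(TL_{v,H})|.$$

**Lemma 6.** *There is $c_0>0$ with the following property. For every $(x_0,v_0)\in\Gamma_u\cap(K\times I)$ there are arbitrarily small dyadic $H,T$ such that the solution rescaled with parameters $(x_0,v_0,H,T)$ satisfies $|U|\le1$ on $B_1$, and either*

1. *$H\ge T^{3/2}$ and $\nu^U(B_{1/4})\ge c_0$, or*
2. *$H<T^{3/2}$.*

*Proof.* Fix a small dyadic $\lambda=\lambda(n)$. Put $h=\lambda^2$ and $\mathcal E=\lambda\operatorname{diag}(1,h,\dots,h^{n-1})B_1$. We claim that if $H$ and $c_0$ are small, $|U|\le1$ on $B_1$, and $\nu^U(B_{1/4})<c_0$, then $|U|\le h$ on $\mathcal E$.

Suppose not. By (A), a sequence of counterexamples $U_k$, with $H$ and $c_0$ tending to zero, converges in $L^1_{\rm loc}$ to some $U_\infty$. By (2),
$$f_*(w)\cdot\nabla\mathbf 1_{U_\infty>w}=0\quad\text{in }B_{1/4},\text{ for a.e. }w.$$
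Choose such levels $h/2>w_1>\dots>w_n>h/4$, separated by at least $h/(8n)$. The difference of two points of $2\mathcal E$ can be written as $\sum s_if_*(w_i)$ with $|s_i|\le C\lambda$. For small $\lambda$, the corresponding polygonal path stays in $B_{1/4}$.

Transporting successively along its sides shows that, for a.e. $y,y'\in2\mathcal E$, the inequality $U_\infty(y)>h/2$ implies $U_\infty(y')>h/4$. So either $U_\infty\le h/2$ or $U_\infty\ge h/4$ a.e. in $2\mathcal E$.

In the second case, (B) gives $U_k\ge h/8$ near $0$ for large $k$. This is impossible, because $U_k$ is continuous at $0$ with value $0$. In the first case, (B) gives $U_k\le h$ on $\mathcal E$ for large $k$. The lower bound is symmetric, and the claim follows.

Now start with any small dyadic $H$. By continuity, there is a dyadic $T\le H$ for which $|U|\le1$. If neither alternative holds, the claim lets us replace $(H,T)$ by $(\lambda^2H,\lambda T)$ while keeping $|U|\le1$. Each replacement multiplies $H/T^{3/2}$ by $\lambda^{1/2}$, so the process stops. ∎

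Let $E_{H,T}$ be the set of points of $\Gamma_u\cap(K\times I)$ for which $(H,T)$ satisfies the conclusion of Lemma 6. We estimate its outer measure.

Fix a small $\theta>0$. Let $v$ range over a $\theta H$-spaced grid in $I$, and let $x$ range over $\theta TL_{v,H}\mathbb Z^n$. Consider the boxes with parameters $(x,v,H,T/2)$ that meet $K$. For each $v$ they have bounded overlap. So do the sets $R\times[v-2H,v+2H]$ as $v$ varies.

For $|v-v_0|\le\theta H$ we have $L_{v,H}^{-1}L_{v_0,H}=\mathrm{Id}+O(\theta)$. Hence, for each $(x_0,v_0)\in E_{H,T}$, some grid box $R$ contains $x_0$ in its inner half and satisfies
$$x_0+TL_{v_0,H}B_{1/4}\subset R\subset x_0+TL_{v_0,H}B_1.$$
Its rescaled solution $U_R$ is normalized. Let $\mathcal R$ be the family of grid boxes selected in this way.

**Case $H<T^{3/2}$.** There are at most $C/H$ values of $v$, so
$$m(E_{H,T})\le C\sum_{\mathcal R}\omega_R\le CH/T. \tag{10}$$

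**Case $H\ge T^{3/2}$.** Each selected box satisfies $m(R\times[v-2H,v+2H])\ge c\,\omega_R$. Thus $\sum_{\mathcal R}\omega_R\le C$.

Take $\sigma=s/2$. For fixed $v$, put
$$\Lambda=\tfrac T2L_{v,H},\qquad k(h)=|\det\Lambda|^{-1}|\Lambda^{-1}h|^{-n-\sigma}\mathbf 1_{|\Lambda^{-1}h|<2}.$$
Changing variables gives
$$\omega_RD(U_R)=H\int_R\int_Rk(y-x)\,m_{u(y)}(dx)\,dy,\qquad\int k(h)|h|^s\,dh\le CT^s.$$
Apply Lemma 3 for each $v$ and sum over the at most $C/H$ values. This yields $\sum_{\mathcal R}\omega_RD(U_R)\le CT^s$. Proposition 4 and Hölder's inequality now give
$$m(E_{H,T})\le C\sum_{\mathcal R}\omega_RD(U_R)^\gamma\le CT^{s\gamma}. \tag{11}$$

Summing (10) and (11) over small dyadic $H$ and $T$, we find
$$\sum_{H,T}m(E_{H,T})\le C\sum_T\big(T^{1/2}+T^{s\gamma}|\log T|\big)<\infty.$$
By Lemma 6, every point of $\Gamma_u\cap(K\times I)$ belongs to infinitely many $E_{H,T}$. The Borel–Cantelli lemma shows that this set is $m$-null. Hence $\nu(\Omega\setminus J)=0$, and the jump formula follows from [DOW]. ∎

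## 5. Proof of Theorem 2

We repeatedly replace shocks by weaker shocks of larger area, with almost no increase in $|m|$. The lamination and exhaustion scheme comes from convex integration [MS]. The thin tubes used to obtain exact solutions are reminiscent of Mikado flows [DS].

It suffices to work in $\mathbb R^3$ with the first three components of $A$, and then extend the solution constantly in the other variables.

Choose a short open interval $I$ on which $\det(a(v_1),a'(v_2),a''(v_3))\ne0$ for all $v_1,v_2,v_3\in I$. By Rolle's theorem, *no four points of the arc $A(I)$ are coplanar*. The affine determinant of four ordered points therefore has constant sign. By Cramer's rule, the affine dependence among five ordered points has nonzero coefficients of alternating signs.

### 5.1. Two replacement rules

A solution is *polyhedral* if it takes finitely many values in $I$, each on a locally finite union of convex polyhedra. Up to segments, its jump set consists of relatively open planar *patches*, near which it is a planar shock.

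Write $[w_0,w_1;\xi]$ for a patch with states $w_0<w_1$, area $|\xi|$, and normal $\xi/|\xi|$ pointing towards $w_1$. Set
$$P(v)=\xi\cdot(A(v)-A(w_0)).$$
The Rankine–Hugoniot condition is $P(w_1)=0$. The patch contributes $\int_{w_0}^{w_1}P$ to the total of $m$. It contributes $\int_{w_0}^{w_1}|P|$, called its *cost*, to the total of $|m|$.

**Lemma 7.** *The following replacements are possible:*

* **(W)** $[w_0,w_1;\xi_1+\xi_2]\rightsquigarrow[w_0,w_1;\xi_1]+[w_0,w_1;\xi_2]$, *if $\xi_1,\xi_2$ are independent and orthogonal to $A(w_1)-A(w_0)$;*
* **(S)** $[w_0,w_1;\xi]\rightsquigarrow[w_0,w';\xi]+[w',w_1;\xi]$, *if $w_0<w'<w_1$ and $P(w')=0$.*

*Precisely, for every $\tau>0$ the solution can be modified in a compact subset of any neighbourhood of the patch, using values within $\tau$ of $[w_0,w_1]$, so that it remains a polyhedral solution. The patch is replaced by finitely many patches with the listed states and normals, whose total areas are within $\tau$ of those listed, and by other jumps of total area at most $\tau$.*

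*Proof.* We first modify a single planar shock $u_0$. Let
$$b=A(w_1)-A(w_0),\quad\Pi=\xi^\perp,\quad X_0=\{\xi\cdot x<0\},\quad X_1=\{\xi\cdot x>0\}.$$

**Step 1: frames.** A *frame* for a vector $d\neq0$ is a map $\pi x=(\alpha\cdot x,\beta\cdot x)$ with $\alpha\times\beta=d$. Frames $\pi,\pi'$ for $d,d'$ are *linked by* $\theta\in\mathbb R^3$ if
$$\theta\cdot d=\theta\cdot d'=1,\qquad\pi=\pi'\text{ on }\theta^\perp.$$
Given $\pi$ and such a $\theta$, the map $\pi'=\pi-(\pi d')\otimes\theta$ is a linked frame for $d'$. Indeed, it annihilates $d'$, and $\theta\cdot(\alpha\times\beta)$ depends only on the restriction of the frame to $\theta^\perp$.

Let $d,d',d''$ be a basis. A frame for $d$ is determined by the $2\times2$ matrix $(\pi d',\pi d'')$, whose determinant is $\det(d,d',d'')$. Linking $d\to d'\to d$ by $\theta$ and then $\tilde\theta$ changes $\pi$ into $\pi+(\pi d')\otimes(\tilde\theta-\theta)$. This adds an arbitrary multiple of the first column to the second. Using $d''$ gives the other column operation.

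These operations generate $SL_2(\mathbb R)$. So *any two frames for $d$ are joined by a finite chain of linked frames for $d,d',d''$.*

**Step 2: arches.** Choose three values $p_j\in I$ within $\tau$ of $[w_0,w_1]$, with $P(p_j)\ne0$: one below $w_0$, one in $(w_0,w_1)$ and one above $w_1$. For $k=0,1$, the vectors $d_j^k=A(p_j)-A(w_k)$ form a basis. Let $\mathcal K_k$ be the open cone they generate.

By the alternation of signs, the open triangle with vertices $A(p_j)$ meets the open chord from $A(w_0)$ to $A(w_1)$. Hence
$$b\in\mathcal K_0,\qquad-b\in\mathcal K_1,$$
and the numbers $\xi\cdot d_j^k=P(p_j)$ take both signs. Relabel so that $P(p_1)\le P(p_2)\le P(p_3)$.

Suppose that $x,y\in\Pi$ and $y-x=\sum s_jd_j^k\in\mathcal K_k$. Traverse these three vectors in the order $1,2,3$ if $k=0$, and $3,2,1$ if $k=1$. The resulting path from $x$ to $y$ lies in $X_k$ except for its endpoints. Equip it with linked reference frames.

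We can prescribe its initial and final frames arbitrarily. To do so, insert chains from Step 1 at both ends. Give their sides very small lengths, with the outermost sides much longer than the others, and shorten the three original sides to preserve the endpoint. The path still lies in $X_k$. It is simple, because all its directions belong to one basis.

We call this framed path an *arch*. If its sides are $s_id_i$, its *weight* is $\sum s_i|\pi_i|$. By making the inserted sides short enough, we keep the weight bounded independently of the prescribed frames.

Arches in opposite half-spaces can be concatenated. The two sides that meet on $\Pi$ carry the same value $p$, so they can be linked by $\theta=\xi/P(p)$. An arch can also be linked to a side lying in $\Pi$, since the two directions are independent.

**Step 3: tubes.** Consider a simple closed polygon with linked frames, made of arches and sides lying in $\Pi$. Each side in $\Pi$ is assigned to the half-space $X_k$ of its two neighbouring arches. We require its direction to be $A(p)-A(w_k)$ for some value $p$, and the vector $\alpha$ of its frame to be an inner normal to $X_k$.

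Write the sides as $[x_i,x_i+s_id_i]$, with link $\theta_i$ at $x_i$. Let $\Delta$ be the unit square or the triangle $\{z_1,z_2\ge0,\ z_1+z_2\le1\}$. For small $r>0$ define
$$S_i=\{x:\pi_i(x-x_i)\in r\Delta,\ \ \theta_i\cdot(x-x_i)\ge0,\ \ \theta_{i+1}\cdot(x-x_{i+1})\le0\}.$$
These prisms have disjoint interiors. Each lies in the closure of its assigned half-space, because both its end faces do.

Consecutive prisms share an end face, across which $d_i$ and $d_{i+1}$ have equal normal components. The lateral faces of $S_i$ are parallel to $d_i$. Thus $\sum d_i\mathbf 1_{S_i}$ is divergence free.

On each $S_i$, replace $u_0$ by the value carried by that side. This adds exactly $\sum d_i\mathbf 1_{S_i}$ to $A(u_0)$, and so produces a polyhedral solution. The lateral face of $S_i$ over an edge vector $(e_1,e_2)$ of $\Delta$ has area
$$rs_i|e_1\beta_i-e_2\alpha_i|+O(r^2).$$
In particular, an arch of bounded weight contributes area at most $Cr+O(r^2)$.

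**Step 4: a loop for (W).** After scaling and relabelling, assume that $\xi_1\times\xi_2=b$. Choose a small $e\in\Pi$ not parallel to $b$, and a large $N$. Use the triangular cross-section and the following loop:

* the side from $0$ to $Nb$, assigned to $X_0$, with value $w_1$ and frame $(-\xi,\xi_1)$;
* an arch in $X_0$ to $(N+1)b+e$, then an arch in $X_1$ to $Nb+2e$;
* the side from $Nb+2e$ to $2e$, assigned to $X_1$, with value $w_0$ and frame $(\xi,-\xi_2)$;
* an arch in $X_1$ to $e-b$, then an arch in $X_0$ to $0$.

Up to translation the arches do not depend on $N$, so the loop is simple for large $N$. The two long prisms form a trough and a ridge on the shock. They remove area $2rN|\xi|$ from it and create patches with states $w_0,w_1$, normals $\xi_i/|\xi_i|$ and areas $2rN|\xi_i|$, up to $O(r^2)$. All other changes have area at most $Cr+O(r^2)$. Taking $N$ large and then $r$ small makes the relative error arbitrarily small.

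**Step 5: a loop for (S).** Let $d=A(w')-A(w_1)\in\Pi$, and choose $\zeta$ with $\xi\times\zeta=d$. Fix $N$ with $2Nb-d\in\mathcal K_0$. Use the square cross-section and the following loop:

* the side from $0$ to $d$, assigned to $X_1$, with value $w'$ and frame $(L\xi,\zeta/L)$, where $L$ is large;
* an arch in $X_1$ to $d-Nb$, an arch in $X_0$ to $Nb$, and an arch in $X_1$ to $0$.

The two arches in $X_1$ lie in $d+\overline{\mathcal K_1}$ and $-\overline{\mathcal K_1}$. If they met, then $-d\in\overline{\mathcal K_1}$. This would give an affine dependence among five points of the arc with only one negative coefficient, which is impossible. So the loop is simple.

The first prism is a thin slab with value $w'$. It performs (S) on area $rL|\xi|+O(r^2)$. All other changes have area at most $Cr+O(r^2)$, with $C$ independent of $L$. Take $L$ large and then $r$ small.

**Step 6: exhaustion.** Each of the two modifications is supported in a compact polyhedral set that meets $\Pi$ in positive area. Cover half of the unmodified part of the given patch by finitely many disjoint small discs. Put a scaled copy of the modification in each corresponding ball, choosing the balls disjoint from earlier copies. This modifies a fixed fraction of the remaining area. Finitely many repetitions prove the lemma. ∎

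### 5.2. Weakening a shock at almost no cost

**Lemma 8.** *Let $\delta,\tau>0$. Finitely many applications of (W) and (S) turn any $[w_0,w_1;\xi]$ into patches of amplitude at most $\delta$, increasing the total cost by at most $\tau$.*

*Proof.* The function $P$ has at most one zero in $(w_0,w_1)$. If it has one, apply (S), which preserves the cost. We may therefore assume that $P>0$ on $(w_0,w_1)$; the negative case is symmetric. We may also assume that $w_1-w_0>\delta$.

Put $\varepsilon=(w_1-w_0-\delta)/N$, with $N$ so large that $\varepsilon<\delta/2$. Choose nonzero $\xi_1,\xi_2\perp A(w_1)-A(w_0)$ whose functions $P_1,P_2$ vanish at $w_0+\varepsilon$ and $w_1-\varepsilon$, respectively. Each $P_i$ then has exactly three zeros. We can choose the signs so that
$$P_1>0\text{ on }(w_0+\varepsilon,w_1),\qquad P_2>0\text{ on }(w_0,w_1-\varepsilon).$$
The vectors $\xi_1,\xi_2$ are independent, so $\xi=c_1\xi_1+c_2\xi_2$. Evaluating $P$ at $w_0+\varepsilon$ and $w_1-\varepsilon$ shows that $c_1,c_2>0$. Absorb these constants into $\xi_1,\xi_2$.

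Rules (W) and (S) now give two long patches
$$[w_0+\varepsilon,w_1;\xi_1],\qquad[w_0,w_1-\varepsilon;\xi_2],$$
on which $P_i>0$, and two short patches of amplitude $\varepsilon$. Repeat on the long patches. After $N$ rounds, all amplitudes are at most $\delta$.

A short patch costs at most $C\varepsilon^2|\xi_i|$. By compactness, the associated long patch costs at least $c_\delta|\xi_i|$, since its amplitude is at least $\delta$. Let $E_j$ be the cost of the long patches after round $j$, and $e_j$ the cost of the short patches created in that round. Both rules preserve the signed integral of $P$, so
$$E_j\le E_{j-1}+e_j,\qquad e_j\le C_\delta\varepsilon^2E_j.$$
Since $N\varepsilon^2\to0$, the final cost $E_N+\sum e_j$ is at most $(1+o(1))E_0$ as $N\to\infty$. ∎

### 5.3. The limit

Start with a planar shock $u_0$ for which $P>0$ on $(w_0,w_1)$. To obtain one, take $\xi$ normal to the plane through $A(w_0),A(w_1),A(w_2)$, where $w_0<w_1<w_2$. All modifications will be made compactly inside the open cylinder over a unit square of the shock plane, and then repeated periodically. Masses and areas are counted per period. Let $E_*>0$ be the cost of $u_0$.

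Let $\tau_k\le2^{-k}$ be positive numbers, chosen successively below, with $\sum\tau_k\le\tau$. Apply Lemma 8 to every patch, and realize the replacements by Lemma 7 with sufficiently small errors. We obtain polyhedral solutions $u_k$ with the following properties.

1. The cost of $u_k$ exceeds that of $u_{k-1}$ by at most $\tau_k$.
2. The jumps of $u_k$ of amplitude greater than $1/k$ have area at most $\tau_k$.
3. The set $\{u_k\ne u_{k-1}\}$ has volume at most $\tau_k$ and lies within distance $\tau_k$ of the jumps of $u_{k-1}$.
4. For a.e. $x$, the value $u_k(x)$ is within $\tau_k$ of the convex hull of the essential range of $u_{k-1}$ on $B_{\tau_k}(x)$.

By property 3, $u_k$ converges a.e. to a weak solution $u$, which equals $u_0$ outside a slab. By property 1, its kinetic measure $m$ has total variation at most $E_*+\tau$.

A compactly supported modification does not change the integral of $\operatorname{div}q_\eta(u)$. Taking $\eta''=1$, we see that the signed total of the kinetic measure is $E_*$ at every stage. The supports lie in a fixed compact set modulo periods, so the same holds in the limit. Thus $m\ne0$, and its negative part has mass at most $\tau/2$.

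We now choose the $\tau_k$ so as to obtain continuity. By property 2, the points where the local oscillation of $u_k$ exceeds $1/k$ have $\mathcal H^2$-measure at most $2^{-k}$. Cover them by a periodic union $O_k$ of open balls with $\sum r^2\le C2^{-k}$ per period. By compactness, there is $\rho_k>0$ such that
$$\operatorname*{ess\,osc}_{B_{2\rho_k}(x)}u_k\le1/k\qquad(x\notin O_k).$$
Require the later parameters to satisfy $\sum_{j>k}\tau_j\le\min(\rho_k,1/k)$. By property 4, the essential oscillation of $u$ on $B_{\rho_k}(x)$ is then at most $3/k$ for $x\notin O_k$. Hence $u$ is continuous outside the $\mathcal H^2$-null set $\bigcup_l\bigcap_{k\ge l}O_k$.

After extension to $\mathbb R^n$, the discontinuity set is $\mathcal H^{n-1}$-null.

### 5.4. The production is diffuse

If $V$ is a bounded vector field whose divergence is a measure, then
$$|\operatorname{div}V|(E)\le C_n\|V\|_\infty\mathcal H^{n-1}(E) \tag{12}$$
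for every Borel set $E$ [Ši]. Applying this to all entropy fluxes shows that $\nu$ vanishes on the discontinuity set of $u$. So $m$ is carried by $\Gamma_u$, and
$$|\operatorname{div}q_\eta(u)|=|\eta''(u)|\,\nu. \tag{13}$$

We compare (12) and (13) as in [LLP]. Take $\eta''(v)=\cos kv$ and $\eta''(v)=\sin kv$, with fluxes normalized so that $\|q_\eta(u)\|_\infty\le C/k$. Then
$$\nu(E)\le\int_E\big(|\cos ku|+|\sin ku|\big)\,d\nu\le\frac Ck\,\mathcal H^{n-1}(E).$$
Letting $k\to\infty$ shows that $\nu$ vanishes on every Borel set of finite, hence of $\sigma$-finite, $\mathcal H^{n-1}$ measure. By the density theorem for Radon measures, $J$ is such a set. This proves Theorem 2. ∎
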